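# Sharp bounds for non-expansive embeddings of Euclidean metrics and for the Johnson–Lindenstrauss extension theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spalding-Jamieson proved that every $n$-point Euclidean metric has a non-expansive embedding into the line with average distortion $O(\sqrt{\log n/\log\log n})$. We show that one random non-expansive embedding achieves this bound in expectation for *every pair* of points. We also find the sharp constant: in both problems the answer is $(1+o(1))\sqrt{\pi\log n/\log\log n}$. The result extends, with sharp constants, to all moments and all target dimensions. The same method closes the gap left in the 1984 extension theorem of Johnson and Lindenstrauss. The optimal loss in extending a Hilbert-valued Lipschitz map from $n$ points is $(2/\sqrt\pi+o(1))\sqrt{\log n/\log\log n}$.

## 1. Introduction

Logarithms are natural, $|\cdot|$ is the Euclidean norm, and all implied constants are absolute. For a random vector $Y$, write $\|Y\|_p=(\mathbb E|Y|^p)^{1/p}$. Let $Z_k$ be a standard Gaussian vector in $\mathbb R^k$, and put
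$$m_{p,k}=\|Z_k\|_p\asymp\sqrt{p+k}\qquad(p\ge1).$$

We study three quantities.

* **Average distortion.** $A_{p,k}(n)$ is the infimum of those $A$ such that every $n$-point Euclidean set $X$ has a 1-Lipschitz map $f:X\to\mathbb R^k$ with
$$\sum_{x,y\in X}|x-y|^p\le A^p\sum_{x,y\in X}|f(x)-f(y)|^p.$$
* **All-pairs distortion.** $D_{p,k}(n)$ is the infimum of those $D$ such that every such $X$ has a random 1-Lipschitz map $f:X\to\mathbb R^k$ with
$$|x-y|\le D\,\|f(x)-f(y)\|_p\qquad\text{for all }x,y\in X.$$
* **Extension.** $\mathsf e(n)$ is the infimum of those $K$ such that every 1-Lipschitz map into $\ell_2$, defined on at most $n$ points of any metric space, has a $K$-Lipschitz extension to the whole space.

Clearly $1\le A_{p,k}(n)\le D_{p,k}(n)$. In fact $D_{p,k}(n)$ bounds the average distortion for arbitrary nonnegative weights on the pairs.

### Previous results

Matoušek and Rabinovich [MR] studied the all-pairs problem under the name *dominated $\ell_1$ metrics*. Their bounds are
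$$\sqrt{\log n/\log\log n}\lesssim A_{1,1}(n)\le D_{1,1}(n)\lesssim\sqrt{\log n}.$$
Spalding-Jamieson [SJ] recently proved $A_{1,1}(n)\lesssim\sqrt{\log n/\log\log n}$ and deduced the same bound for $A_{2,1}(n)$. That proof works at the scale of the average distance. It does not determine the constant, and it leaves the gap for $D_{1,1}$ open.

For extension, Johnson and Lindenstrauss [JL] proved
$$\sqrt{\log n/\log\log n}\lesssim\mathsf e(n)\lesssim\sqrt{\log n}.$$
The upper bound is the theorem for which they introduced their dimension reduction lemma. Naor and Rabani [NR] record these as the best known bounds, and Mendel [M] gave a simpler proof of the upper one. We know of no improvement in the order of either bound.

### New results

**Theorem 1.** There is an absolute constant $u_0$ with the following property. Let $n\ge2$, $k\ge1$, $1\le p<\infty$, and put $u=\frac{\log n}{p+k}$. If $u\ge u_0$, then both $A_{p,k}(n)$ and $D_{p,k}(n)$ equal
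$$\left(1+O\Big(\frac{\log\log u}{\log u}\Big)\right)\frac1{m_{p,k}}\sqrt{\frac{2\log n}{\log u}}.$$
If $u<u_0$, both are $\Theta(1)$. In particular,
$$A_{1,1}(n)\sim D_{1,1}(n)\sim\sqrt{\frac{\pi\log n}{\log\log n}}.$$

This strengthens the main theorem of [SJ] in three ways. The guarantee holds for every pair, the constant is sharp, and the moment and target dimension are arbitrary and may grow with $n$.

**Theorem 2.** As $n\to\infty$,
$$\mathsf e(n)=\left(1+O\Big(\frac{\log\log\log n}{\log\log n}\Big)\right)\frac2{\sqrt\pi}\sqrt{\frac{\log n}{\log\log n}}.$$

Both upper bounds come from the next theorem. A Gaussian linear functional can have Lipschitz constant of order $\sqrt{\log n}$ on an $n$-point set. We show that deleting each point with small probability reduces this constant.

**Theorem 3 (pruning).** Let $X\subset\mathbb R^N$ have $n\ge16$ points, let $k\ge1$ and $0<\varepsilon\le1$, and put
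$$\lambda=k+\log\frac{\log n}{\varepsilon}.$$
Suppose $L>0$ satisfies
$$L^2\log\frac{L}{240\sqrt\lambda}\ge\log n.\tag{1}$$
Then there is a random pair $(G,S)$ such that:

1. $G$ is a $k\times N$ matrix of independent standard Gaussians;
2. $S\subseteq X$, and $\Pr(x\notin S)\le\varepsilon$ for every $x\in X$;
3. $|G(x-y)|\le L|x-y|$ for all $x,y\in S$.

If $\omega=(\log n)/\lambda$ exceeds a large absolute constant, then (1) holds for
$$L^2=\frac{2\log n}{\log\omega-2\log\log\omega}.\tag{2}$$
Indeed, in that case $L^2/(240^2\lambda)\ge\omega/\log^2\omega$.

### Method and credit

From [SJ] we take the idea of chaining Gaussian-dependent matchings into a reversible walk, and of using Markov type to produce a harmonic sum. Section 2 proves an entropy version of the key lemma of [SJ]. It has the sharp constant and allows the Gaussian to depend on the starting point, so it applies to very sparse matchings.

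Section 3 uses this to treat all scales at once. Counting scales by volume growth is in the spirit of [KLMN]. Deleting a matching of bad pairs goes back to [ARV], and we use the weighted vertex cover procedure of [BE]. The upper bound in Theorem 2 combines Theorem 3 with Mendel's Gaussian averaging of scalar extensions [M]. The lower bounds use Euclidean nets, with parameters chosen to give the exact constants.

### Standard tools

Besides basic properties of relative entropy and mutual information, we use the following facts.

**Gaussian concentration.** For $s\ge0$,
$$\log\mathbb Ee^{s|Z_k|}\le s\sqrt k+\frac{s^2}2,\qquad \Pr(|Z_k|>\sqrt k+s)\le e^{-s^2/2},\qquad \mathbb E|Z_k|\ge\sqrt{k-1}.\tag{3}$$

**Markov type [B].** A stationary reversible Markov chain $(X_i)$ on a finite Euclidean set satisfies $\|X_i-X_0\|_2\le\sqrt i\,\|X_1-X_0\|_2$.

**Kirszbraun's theorem.** A Lipschitz map from a subset of one Euclidean space to another Euclidean space extends to the whole domain space with the same Lipschitz constant.

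From now on, $\ell=\log n$.

## 2. An entropy inequality

Let $\gamma$ be the standard Gaussian measure on $k\times N$ matrices. For a random matrix $\Gamma$ and a finitely valued random variable $W$, define
$$\mathcal K(\Gamma\mid W)=\sum_w\Pr(W=w)\,\mathrm{KL}\big(\mathrm{Law}(\Gamma\mid W=w)\,\big\|\,\gamma\big).$$
The chain rule for relative entropy gives
$$\mathcal K(\Gamma\mid W,W')=\mathcal K(\Gamma\mid W)+I(\Gamma;W'\mid W).\tag{4}$$

**Lemma 4.** For every function $v$ with values in $\mathbb R^N$,
$$\mathbb E|\Gamma v(W)|\le\Big(\sqrt k+\sqrt{2\mathcal K(\Gamma\mid W)}\Big)\|v(W)\|_2.$$

*Proof.* Condition on $W=w$ and apply the variational inequality $\mathbb E_\nu\phi\le\mathrm{KL}(\nu\|\gamma)+\log\mathbb E_\gamma e^\phi$ to $\phi(g)=s|gv(w)|$. Using (3) and averaging over $w$ gives
$$s\,\mathbb E|\Gamma v(W)|\le\mathcal K(\Gamma\mid W)+s\sqrt k\,\|v(W)\|_2+\frac{s^2}2\|v(W)\|_2^2.$$
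Divide by $s$ and optimize over $s>0$. ∎

**Lemma 5.** Let $U,V$ take values in an $n$-point subset of $\mathbb R^N$. Suppose $(\Gamma,U,V)$ and $(\Gamma,V,U)$ have the same law. Put $\sigma=\|U-V\|_2$ and $\kappa=\mathcal K(\Gamma\mid U)$, and assume $\sigma>0$. If $t,b>0$ satisfy
$$\mathbb E|\Gamma(U-V)|\ge t\sigma,\qquad b\ge2\sqrt k+2\sqrt{2\kappa},$$
then
$$t^2\log\frac t{e^2b}\le\log n.$$

*Proof.* We may assume $t\ge b$. Let $X_0$ have the law of $U$. Given the past, draw $(\Gamma_i,X_i)$ from the conditional law of $(\Gamma,V)$ given $U=X_{i-1}$. By the symmetry assumption, $(X_i)$ is stationary and reversible, and each triple $(\Gamma_i,X_{i-1},X_i)$ has the law of $(\Gamma,U,V)$. Markov type gives $\|X_i-X_0\|_2\le\sigma\sqrt i$.

Put $a_i=I(\Gamma_i;X_0\mid X_i)$. Given $X_{i-1}$, the pair $(\Gamma_i,X_i)$ is independent of $X_0$. By data processing,
$$a_i=I(X_0;\Gamma_i,X_i)-I(X_0;X_i)\le I(X_0;X_{i-1})-I(X_0;X_i).$$
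The right side telescopes, so
$$\sum_{i\ge1}a_i\le H(X_0)\le\log n.\tag{5}$$

The same conditional independence gives $\mathcal K(\Gamma_i\mid X_{i-1},X_0)=\kappa$. By symmetry, $\mathcal K(\Gamma_i\mid X_i)=\kappa$. Hence (4) gives $\mathcal K(\Gamma_i\mid X_i,X_0)=\kappa+a_i$. Applying Lemma 4 twice,
$$\begin{aligned}
t\sigma&\le\mathbb E|\Gamma_i(X_i-X_0)|+\mathbb E|\Gamma_i(X_{i-1}-X_0)|\\
&\le\sigma\sqrt i\,\Big(2\sqrt k+\sqrt{2\kappa+2a_i}+\sqrt{2\kappa}\Big)\\
&\le\sigma\sqrt i\,\big(b+\sqrt{2a_i}\big).
\end{aligned}$$

Let $r=\lfloor t^2/b^2\rfloor$. For $i\le r$ we have $t/\sqrt i\ge b$, and therefore
$$2a_i\ge\Big(\frac t{\sqrt i}-b\Big)^2\ge\frac{t^2}i-\frac{2tb}{\sqrt i}.$$
Now $\sum_{i\le r}1/i\ge\log(r+1)\ge2\log(t/b)$ and $\sum_{i\le r}i^{-1/2}\le2\sqrt r\le2t/b$. Thus (5) yields
$$2\log n\ge2t^2\log(t/b)-4t^2,$$
which is the claim. ∎

## 3. Proof of Theorem 3

By (1), $L>240\sqrt\lambda$. Set
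$$h=\lceil\ell\rceil,\qquad M=(h+3)\log_2n,\qquad\Lambda=\log(\ell/\varepsilon),$$
so that $\lambda=k+\Lambda$. Since $n\ge16$, we have $h\ge3$, $\Lambda\ge1$, and $2hM\le18\ell^3\le\ell^6$. Hence
$$\log(2hM/\varepsilon)\le6\Lambda.\tag{6}$$

Call a pair $\{x,y\}\subset X$ *steep* for a matrix $g$ if $|g(x-y)|>L|x-y|$. We must delete at least one endpoint of every steep pair.

### Step 1: Each point has few active scales

Let $B(x,r)$ denote the closed ball in $X$. Call $j\in\mathbb Z$ *active at $x$* if
$$\#B(x,2^{j+3})\ge2\,\#B(x,2^{j-h}).$$
At most $M$ integers are active at any given $x$, because
$$\sum_{j\in\mathbb Z}\log_2\frac{\#B(x,2^{j+3})}{\#B(x,2^{j-h})}=(h+3)\log_2n=M.$$

If $j$ is inactive at both $y$ and $y'$, then
$$|y-y'|\le2^{j+2}\quad\Longrightarrow\quad|y-y'|\le2^{j-h+1}.\tag{7}$$
To see this, suppose the implication fails. Then $B(y,2^{j-h})$ and $B(y',2^{j-h})$ are disjoint. By symmetry, assume the first has no more points than the second. Both lie in $B(y,2^{j+3})$, so $j$ is active at $y$, a contradiction.

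The *scale* of a pair $\{x,y\}$ is the integer $j$ with $2^j\le|x-y|<2^{j+1}$. By (7), the scale of a pair is active at one of its endpoints at least. Call the pair *balanced* if its scale is active at both.

### Step 2: Unbalanced pairs

Let $Y_{x,j}$ be the set of those $y$ such that $\{x,y\}$ has scale $j$ and $j$ is inactive at $y$. Let $R_1(g)$ be the set of points $x$ that form a steep pair with some $y\in\bigcup_jY_{x,j}$. Then $R_1(g)$ meets every steep unbalanced pair. We claim that, for $G\sim\gamma$,
$$\Pr(x\in R_1(G))<\varepsilon/2\qquad\text{for every }x\in X.\tag{8}$$

Fix $x$. If $Y_{x,j}$ is nonempty, then $j$ is active at $x$. So at most $M$ of these sets are nonempty. By (7), $Y_{x,j}$ has diameter at most $2^{j-h+1}$. Choose a point $y_j$ in each nonempty $Y_{x,j}$.

If $y\in Y_{x,j}$ and $\{x,y\}$ is steep, then $|G(x-y)|>L2^j$. Hence at least one of the following holds:
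$$|G(x-y_j)|>L2^{j-1}\ge\frac L4|x-y_j|,\qquad |G(y_j-y)|>L2^{j-1}\ge2^h\frac L4|y_j-y|.$$
There are at most $M$ events of the first kind and at most $n$ of the second. By (3), $\Pr(|Gv|>s|v|)\le e^{-s^2/8}$ whenever $s\ge2\sqrt k$. Since $L/4>60\sqrt\lambda$,
$$\Pr(x\in R_1(G))\le Me^{-450\lambda}+ne^{-450\cdot4^h\lambda}\le(M+1)e^{-450\lambda}<\varepsilon/2.$$
The last inequality follows from (6). This proves (8).

### Step 3: Balanced pairs

Fix a probability measure $\mu$ on $X$ and an ordering of the pairs. Given $g$, run the following procedure. Give each point $x$ capacity $\mu(x)$, and go through the steep balanced pairs in order. For the pair $\{x,y\}$, let $w_g(x,y)=w_g(y,x)$ be the smaller of the two remaining capacities, and subtract it from both. Set $w_g=0$ on all other pairs.

Let $R_2(g)$ be the set of points whose final capacity is zero. It meets every steep balanced pair, and
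$$\sum_yw_g(x,y)\le\mu(x),\qquad\mu(R_2(g))\le\sum_{x,y}w_g(x,y).\tag{9}$$
These objects depend only on which pairs are steep, so they are measurable in $g$. We claim that
$$\mathbb E\sum_{x,y}w_G(x,y)\le\varepsilon/2.\tag{10}$$

Suppose not. For $s\in\mathbb Z$, let $P_s$ be the set of ordered pairs with
$$2^{s/h}\le|x-y|<2^{(s+1)/h}.$$
These pairs have scale $\lfloor s/h\rfloor$. Let $T_s$ be the set of points at which $\lfloor s/h\rfloor$ is active, and let
$$\beta_s=\mathbb E\sum_{(x,y)\in P_s}w_G(x,y).$$
By assumption $\sum_s\beta_s>\varepsilon/2$, while Step 1 gives $\sum_s\mu(T_s)\le hM$. So we can fix $s$ with
$$\beta_s>\frac{\varepsilon}{2hM}\,\mu(T_s).\tag{11}$$

Define a random triple $(\Gamma,U,V)$ by
$$\Pr(\Gamma\in dg,\ U=x,\ V=y)=\beta_s^{-1}\,\mathbf 1_{P_s}(x,y)\,w_g(x,y)\,\gamma(dg).$$
Its law is symmetric in $U$ and $V$. Let $\nu$ be the law of $U$. Since only balanced pairs carry weight, $\nu$ is supported on $T_s$.

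By (9), the conditional law of $\Gamma$ given $U=x$ has density at most $\mu(x)/(\beta_s\nu(x))$ with respect to $\gamma$. Jensen's inequality, (11) and (6) give
$$\kappa:=\mathcal K(\Gamma\mid U)\le\sum_{x:\,\nu(x)>0}\nu(x)\log\frac{\mu(x)}{\beta_s\nu(x)}\le\log\frac{\mu(T_s)}{\beta_s}\le6\Lambda.$$
By Cauchy–Schwarz,
$$2\sqrt k+2\sqrt{2\kappa}\le2\sqrt{13\lambda}\le8\sqrt\lambda=:b.$$

Almost surely, $(U,V)$ lies in $P_s$ and is steep for $\Gamma$. Thus $\mathbb E|\Gamma(U-V)|\ge L2^{s/h}$ and $0<\|U-V\|_2\le2^{(s+1)/h}$. Lemma 5 therefore applies with $t=2^{-1/h}L$, and gives
$$L^2\log\frac t{e^2b}\le4^{1/h}\ell\le\Big(1+\frac3h\Big)\ell\le\ell+3.$$
On the other hand, $t\ge L/2$ and $16e^2<120$. So (1) gives
$$L^2\log\frac t{e^2b}\ge L^2\log\frac L{120\sqrt\lambda}\ge\ell+L^2\log2>\ell+3.$$
This contradiction proves (10).

### Step 4: From every measure to every point

Call a measurable map $g\mapsto S(g)\subseteq X$ a *rule* if, for every $g$, the set $S(g)$ contains no pair that is steep for $g$. By (8), (9) and (10), for every probability measure $\mu$ the rule $S(g)=X\setminus(R_1(g)\cup R_2(g))$ satisfies
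$$\sum_x\mu(x)\Pr(x\notin S(G))<\varepsilon.\tag{12}$$

Let $\mathcal P\subset\mathbb R^X$ be the convex hull of the vectors $(\Pr(x\notin S(G)))_{x\in X}$ over all rules. Suppose $\mathcal P$ were disjoint from $(-\infty,\varepsilon]^X$. Finite-dimensional separation would give a nonzero $\mu\in\mathbb R^X$ such that $\langle\mu,a\rangle\ge\langle\mu,a'\rangle$ for all $a\in\mathcal P$ and $a'\in(-\infty,\varepsilon]^X$. Such a $\mu$ is nonnegative, so we may normalize it to be a probability measure. Then $\langle\mu,a\rangle\ge\varepsilon$ throughout $\mathcal P$, contradicting (12).

Hence some finite mixture of rules deletes each point with probability at most $\varepsilon$. Draw a rule from this mixture independently of $G$, and put $S=S(G)$. ∎

## 4. Proof of Theorem 1

### Upper bound

Assume $u\ge u_0$, with $u_0$ large. Choose an absolute constant $c\ge1$ such that $m_{2p,k}\le c\,m_{p,k}$ for all $p,k$. We apply Theorem 3 with
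$$\varepsilon=\tfrac12c^{-2p}\ell^{-2}.$$
Since $\ell=u(p+k)$, we have $\lambda=O(p+k+\log u)$. Thus $\omega=\ell/\lambda\gtrsim u/\log u$, and (2) gives
$$L\le\left(1+O\Big(\frac{\log\log u}{\log u}\Big)\right)\sqrt{\frac{2\ell}{\log u}}.$$

By Kirszbraun's theorem, the map $x\mapsto Gx/L$ on $S$ extends to a 1-Lipschitz map $f:X\to\mathbb R^k$. To make the choice measurable, take the lexicographically least element of the compact set of such extensions. Take $f=0$ if $S$ is empty.

Fix $x,y\in X$, and let $E$ be the event that $x\notin S$ or $y\notin S$. Then $\Pr(E)\le2\varepsilon$. By Cauchy–Schwarz,
$$\begin{aligned}
L^p\,\mathbb E|f(x)-f(y)|^p&\ge\mathbb E|G(x-y)|^p-\mathbb E\big[|G(x-y)|^p\mathbf 1_E\big]\\
&\ge\big(m_{p,k}^p-\sqrt{2\varepsilon}\,m_{2p,k}^p\big)|x-y|^p\\
&\ge(1-1/\ell)\,m_{p,k}^p\,|x-y|^p.
\end{aligned}$$
Hence $D_{p,k}(n)\le L/((1-1/\ell)m_{p,k})$, as required.

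If $u<u_0$, increase $n$ until $u_0\le u\le u_0+1$. Since $D_{p,k}(n)$ is nondecreasing in $n$, the bound just proved gives $D_{p,k}(n)=O(1)$.

### Lower bound

We need a standard Gaussian comparison, whose proof we recall.

**Lemma 6.** If $F:\mathbb R^d\to\mathbb R^k$ is 1-Lipschitz and $\mathbb EF(Z_d)=0$, then $\|F(Z_d)\|_p\le m_{p,k}$ for all $p\ge1$.

*Proof.* Let $\xi,\xi'$ be independent standard Brownian motions in $\mathbb R^d$ and $\mathbb R^k$. For $0\le s<1$, let $Q_s$ be the derivative at $\xi_s$ of the smooth 1-Lipschitz map $z\mapsto\mathbb EF(z+\sqrt{1-s}\,Z_d)$. Then $\|Q_s\|_{\rm op}\le1$, and Itô's formula gives $F(\xi_1)=\int_0^1Q_s\,d\xi_s$. Put
$$Y=\int_0^1(I-Q_sQ_s^{\mathsf T})^{1/2}\,d\xi'_s.$$
By Lévy's characterization of Brownian motion, $F(\xi_1)+Y$ and $F(\xi_1)-Y$ are both standard Gaussian vectors in $\mathbb R^k$. Their average is $F(\xi_1)$, so the triangle inequality finishes the proof. ∎

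Assume $u\ge u_0$, and set
$$q=5\sqrt u\log u,\qquad\rho=\frac{\sqrt{p+k}}{\log u},\qquad d=\Big\lfloor\frac\ell{\log q}-p\Big\rfloor.$$
Since $p+1\le\ell/u$,
$$d=\left(1-O\Big(\frac{\log\log u}{\log u}\Big)\right)\frac{2\ell}{\log u}.\tag{13}$$
In particular, $(p+k)u/\log u\le d\le\ell$ and $\rho\le\sqrt d$. Note also that $q=5\sqrt\ell/\rho$.

We construct an $n$-point set whose uniform measure is close to the Gaussian measure. The ball of radius $2\sqrt d$ about the origin of $\mathbb R^d$ contains a $\rho$-net of size at most
$$(1+4\sqrt d/\rho)^d\le q^d\le nq^{-p}.$$
Project $Z=Z_d$ onto this ball and round to the nearest net point. Let $\nu$ be the law of the result.

Take $\lfloor n\nu(a)\rfloor$ copies of each net point $a$, and add arbitrary further copies until there are $n$ in total. The uniform distribution on this multiset is within total variation distance $q^{-p}$ of $\nu$. Move each copy by at most $\rho$ to make them all distinct, and call the resulting set $X$.

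By construction, a uniform point $U\in X$ can be coupled with $Z$ so that
$$\tau:=\|U-Z\|_p\le\big\|(|Z|-2\sqrt d)_+\big\|_p+2\rho+\frac{4\sqrt d}q.$$
The last term is at most $\rho$. By (3), for $s\ge0$,
$$\Pr(|Z|>2\sqrt d+s)\le e^{-d/2}e^{-s^2/2}=e^{-d/2}\Pr(|Z_2|>s).$$
So the first term is at most $e^{-d/(2p)}m_{p,2}$. Since $d/p\ge u/\log u$, we conclude that $\tau=O(m_{p,k}/\log u)$.

Now let $f:X\to\mathbb R^k$ be 1-Lipschitz, and extend it to $\mathbb R^d$ by Kirszbraun's theorem. Let $(U',Z')$ be an independent copy of $(U,Z)$. The map $(z,z')\mapsto(f(z)-f(z'))/\sqrt2$ is 1-Lipschitz on $\mathbb R^{2d}$ and has Gaussian mean zero. Lemma 6 and (3) give
$$\|f(U)-f(U')\|_p\le\sqrt2\,m_{p,k}+2\tau,\qquad\|U-U'\|_p\ge\sqrt{2(d-1)}-2\tau.$$
Therefore
$$A_{p,k}(n)\ge\big(1-O(1/\log u)\big)\frac{\sqrt d}{m_{p,k}}.$$
Together with (13) and $A_{p,k}\le D_{p,k}$, this proves Theorem 1. ∎

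## 5. Proof of Theorem 2

### Upper bound

First note that $\mathsf e(n)\le\sqrt n<\infty$. Indeed, the image of $n$ points spans at most $n$ dimensions, and each real coordinate extends without loss.

Let $T$ be a set of at most $n$ points in a metric space $(\mathcal M,\operatorname{dist})$, and let $f:T\to\ell_2$ be 1-Lipschitz. We may assume $f(T)\subseteq X\subset\mathbb R^N$ with $\#X=n$. Apply Theorem 3 with $k=1$ and $\varepsilon=\ell^{-3}$, viewing $G$ as a vector in $\mathbb R^N$. Here $\lambda=1+4\log\ell$, so (2) gives
$$L=\left(1+O\Big(\frac{\log\log\ell}{\log\ell}\Big)\right)\sqrt{\frac{2\ell}{\log\ell}}.\tag{14}$$

Define a random function on $\mathcal M$ by McShane's formula:
$$\Phi(z)=\min\big\{\langle G,f(a)\rangle+L\operatorname{dist}(z,a):\ a\in T,\ f(a)\in S\big\}.$$
Put $\Phi=0$ if there is no such $a$. The function $\Phi$ is always $L$-Lipschitz. By property 3 of Theorem 3, $\Phi(a)=\langle G,f(a)\rangle$ whenever $a\in T$ and $f(a)\in S$. Each $\Phi(z)$ has finite moments, so we may define
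$$F(z)=\mathbb E[\Phi(z)\,G]\in\mathbb R^N.$$
For every unit vector $\theta$,
$$|\langle F(z)-F(z'),\theta\rangle|\le L\operatorname{dist}(z,z')\,\mathbb E|\langle G,\theta\rangle|=\sqrt{2/\pi}\,L\operatorname{dist}(z,z').$$
So $F$ is $\sqrt{2/\pi}\,L$-Lipschitz.

We next show that the residual $R=f-F|_T$ has a small Lipschitz constant. For $a,a'\in T$, put
$$\Delta=\langle G,f(a)-f(a')\rangle-(\Phi(a)-\Phi(a')).$$
Then $R(a)-R(a')=\mathbb E[\Delta G]$. Moreover, $\Delta$ vanishes outside an event of probability at most $2\varepsilon$. For a unit vector $\theta$, Cauchy–Schwarz and $\mathbb EZ_1^4=3$ give
$$|\langle R(a)-R(a'),\theta\rangle|\le\sqrt{2\varepsilon}\,\big\|\Delta\langle G,\theta\rangle\big\|_2\le\sqrt{2\varepsilon}\,(\sqrt3+L)\operatorname{dist}(a,a').$$
Thus $R$ is $\eta$-Lipschitz, where $\eta=\sqrt{2\varepsilon}(\sqrt3+L)=O(1/\ell)$.

Adding an extension of $R$ to $F$ gives an extension of $f$. By the definition of $\mathsf e(n)$,
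$$\mathsf e(n)\le\sqrt{2/\pi}\,L+\eta\,\mathsf e(n).$$
Since $\mathsf e(n)$ is finite, $\mathsf e(n)\le\sqrt{2/\pi}\,L/(1-\eta)$. With (14), this is the claimed upper bound.

### Lower bound

We follow the linearization strategy of [JL], keeping track of the constant. A similar trace and divergence argument appears in [PT]. Set
$$\delta=\frac1{\sqrt\ell\,\log\ell},\qquad d=\Big\lfloor\frac\ell{\log(3/\delta)}\Big\rfloor=\left(1-O\Big(\frac{\log\log\ell}{\log\ell}\Big)\right)\frac{2\ell}{\log\ell}.$$
Let $\theta_1,\dots,\theta_r$ be a $\delta$-net of the unit sphere of $\mathbb R^d$, with $r\le(3/\delta)^d\le n$. Define $J:\mathbb R^d\to\ell_\infty^r$ by $Jx=(\langle\theta_i,x\rangle)_{i\le r}$. Then
$$(1-\delta)|x|\le\|Jx\|_{\ell_\infty}\le|x|.$$
So the map $J\theta_i\mapsto\theta_i$ is $(1-\delta)^{-1}$-Lipschitz.

Suppose this map has a $K$-Lipschitz extension from $\ell_\infty^r$ into $\ell_2$. Project the extension orthogonally onto $\mathbb R^d$, and convolve it with a smooth probability density supported in the $\delta$-ball of $\ell_\infty^r$. This gives a smooth $K$-Lipschitz map $F:\ell_\infty^r\to\mathbb R^d$ with
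$$|F(J\theta)-\theta|\le(2K+1)\delta\qquad\text{whenever }|\theta|=1.$$

By the divergence theorem, the mean of $\operatorname{div}(F\circ J)$ over the unit ball equals $d$ times the mean of $\langle F(J\theta),\theta\rangle$ over the unit sphere. Hence, at some point, the derivative $Q$ of $F$ satisfies
$$\operatorname{tr}(QJ)\ge d\,\big(1-(2K+1)\delta\big).$$
The operator $Q:\ell_\infty^r\to\mathbb R^d$ has norm at most $K$. If $Q_1,\dots,Q_r$ are its columns, then
$$\operatorname{tr}(QJ)=\sum_i\langle Q_i,\theta_i\rangle\le\sum_i|Q_i|=\sqrt{\frac\pi2}\;\mathbb E\|Q^{\mathsf T}Z_d\|_{\ell_1}\le K\sqrt{\frac{\pi d}2}.$$
Combining these bounds and using $\delta\sqrt d\le1/\log\ell$, we get
$$K\ge\frac{d(1-\delta)}{\sqrt{\pi d/2}+2d\delta}=\big(1-O(1/\log\ell)\big)\sqrt{\frac{2d}\pi}.$$
It follows that $\mathsf e(n)\ge(1-O(1/\log\ell))\sqrt{2d/\pi}$. Substituting the value of $d$ completes the proof. ∎
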